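\documentclass[12pt,a4paper,twoside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\mC}{\mathbb C}
\newcommand{\mE}{\mathbb E}
\newcommand{\mF}{\mathbb F}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mR}{\mathbb R}
\newcommand{\mT}{\mathbb T}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\ep}{\epsilon}
\newcommand{\emp}{\emptyset}

\begin{document}

\title{Counting integral points on high rank varieties}
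\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a system of $R$ integral forms in $n$ variables, of degrees between $2$ and $D$. We call $F$ a {\it Hardy--Littlewood system} if its integral zeros obey the asymptotic formula predicted by the circle method.

We prove that every system of rank at least $16^{D^2}R$ is a Hardy--Littlewood system. In particular, a smooth complete intersection satisfies the Hasse principle once $n\ge(16^{D^2}+1)R$. The general bounds of Birch, Schmidt, and Browning and Heath-Brown are quadratic in $R$. When all the forms have the same degree $d$, rank greater than $d2^dR$ suffices. This removes the genericity hypothesis from a theorem of Rydin Myerson.

The proof studies the forms of each degree on the variety cut out by the forms of lower degree. Bias on this variety is transported to the ambient space, using bounds on the dimension of ancillary varieties. It is then estimated over finite fields.
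\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a system of $R\ge1$ forms in $\mZ[x_1,\dots,x_n]$, with degrees between $2$ and $D$. Let $F^{(e)}$ be the vector of the $R_e$ forms of degree $e$, and put $\cD=\sum_e eR_e$. We write $\psi(t)=\exp(2\pi it)$.

\begin{definition}[Rank]
The {\em rank} $r=r(F)$ is the least codimension in $\mC^n$ of a set $\{x:\nabla(\beta\cdot F^{(e)})(x)=0\}$, where $2\le e\le D$ and $\beta\in\mC^{R_e}\setminus\{0\}$.
\end{definition}

\begin{definition}[Hardy--Littlewood system]
For $\omega\in C_c^\infty(\mR^n)$ put
\[
S(q,a)=q^{-n}\sum_{x\bmod q}\psi(a\cdot F(x)/q),\qquad
I(\gamma)=\int\omega(x)\psi(\gamma\cdot F(x))\,dx .
\]
We call $F$ a {\em Hardy--Littlewood system} if, for every $\omega$, the expressions
\[
\mathfrak S=\sum_{q\ge1}\ \sum_{a\in(\mZ/q)^R,\ (a,q)=1}S(q,a),\qquad
\mathfrak J=\int_{\mR^R}I(\gamma)\,d\gamma
\]
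converge absolutely, and for some $\delta>0$
\[
N(P):=\sum_{x\in\mZ^n,\ F(x)=0}\omega(x/P)=\mathfrak S\mathfrak J\,P^{n-\cD}+O(P^{n-\cD-\delta}).
\]
\end{definition}

We prove two theorems.

\begin{theorem}\label{mixed}
If $r(F)\ge16^{D^2}R$, then $F$ is a Hardy--Littlewood system.
\end{theorem}

\begin{theorem}\label{equal}
If all the forms have degree $d=D$ and $r(F)>d2^dR$, then $F$ is a Hardy--Littlewood system.
\end{theorem}

\begin{corollary}\label{hasse}
Suppose that the Jacobian of $F$ has rank $R$ at every non-zero complex zero of $F$. Suppose also that $n\ge(16^{D^2}+1)R$, or that all degrees equal $d$ and $n\ge(d2^d+1)R$. Then $F$ is a Hardy--Littlewood system, and the projective variety $F=0$ satisfies the Hasse principle.
\end{corollary}

\begin{proof}
Suppose that $\nabla(\beta\cdot F^{(e)})$ vanishes on a cone of dimension $R$, with $\beta\ne0$. Delete from $F$ one form that occurs in $\beta\cdot F^{(e)}$. The other $R-1$ forms have a common non-zero zero on the cone. By Euler's identity it is a singular zero of $F$, which is excluded. So $r\ge n-R+1$, and one of the theorems applies.

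Given absolute convergence, it is standard \cite{birch} that $\mathfrak S>0$ if $F$ has a non-singular zero over every $\mQ_p$. Likewise $\mathfrak J>0$ if $\omega\ge0$ is positive at a non-singular real zero. Since $n>\cD$, we then have $N(P)\to\infty$.
\end{proof}

\begin{remark}
For non-singular systems of a single degree $d$, Birch \cite{birch} needs $n\ge R(R+1)(d-1)2^{d-1}+R$. Differing degrees were treated by Schmidt \cite{schmidt} and by Browning and Heath-Brown \cite{bh}, whose conditions are also quadratic in $R$. Rydin Myerson reached the linear bound $n\ge(d2^d+1)R$ for $d=2$ \cite{rm1} and for $d=3$ \cite{rm2}. For $d\ge4$ he obtained it only on a Zariski open set of systems \cite{rm3}.

Thus Theorem \ref{equal} adds nothing for $d\le3$, and it improves on Birch's bound whenever $d\ge4$ and $R\ge2$. For differing degrees we know of no earlier bound linear in $R$, even for generic systems.
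\end{remark}

\begin{remark}
The order of growth in $R$ is optimal, since the zero $x=0$ alone violates the asymptotic formula when $n<\cD$. We have not optimized the constant $16^{D^2}$. Theorem \ref{mixed} improves on \cite{bh} only when $R$ is large in terms of $D$.
\end{remark}

\begin{remark}
The guiding idea comes from Kazhdan and Ziegler \cite{kz}. They pass from the isotropic subspaces and cubes of a high rank variety to the whole space, after showing that the configurations where this passage fails form ancillary varieties of large codimension. They also move rank conditions between $\mC$ and finite fields. Here the property being transported is the bias of a form on the integral points of a variety; see Lemmas \ref{degenerate} and \ref{shrink}. Over finite fields, bias relative to a variety was studied by Lampert and Ziegler \cite{lz}.
\end{remark}

\begin{remark}
The principle that large values of an exponential sum repel each other is due to Bentkus and G\"otze \cite{bg}, M\"uller \cite{muller} and Rydin Myerson \cite{rm1}. They use small real shifts of the frequency, whereas we use rational shifts with squarefree denominator. Rydin Myerson has announced a $p$-adic form of repulsion in lectures. We have not seen a written account, and Theorem \ref{equal} may overlap with that work.
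\end{remark}

\section{Notation and key ingredients}

From now on $F$ satisfies the hypothesis of Theorem \ref{mixed} or that of Theorem \ref{equal}. Put
\[
R'=R-R_D,\qquad \rho=r/2-D2^DR',\qquad \theta=DR/\rho .
\]
In both cases
\begin{equation}\label{standing}
r\ge(4D+2)2^DR',\qquad\rho\ge r/4,\qquad\theta\le1/2 .
\end{equation}
In the case of Theorem \ref{equal} we have $R'=0$ and $\theta<2^{1-d}$.

Let $\mT=\mR/\mZ$, and let $\|\alpha\|$ be the distance from $\alpha$ to the nearest integral vector. If $R_e=0$, then $\mT^{R_e}$ is a point of measure one and conditions on $F^{(e)}$ are empty.

The parameter $P$ is large, and $\ep>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $F$, $\omega$, $\ep$ and other fixed parameters. They never depend on $P$, on frequencies, on a prime $p$, or on the constants $c_B$ below. A quantity is {\em negligible} if it is $O(P^{-C})$ for every $C$.

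A {\em superposition of mass $\le t$} is a function $\int\psi(\xi\cdot y)\,d\mu(\xi)$, where $\mu$ has total variation at most $t$. For example, $\exp(-c|y-y_0|^2)$ is a superposition of mass $1$, and $\phi(y/H)$ is one of mass $\le\|\hat\phi\|_1$.

Let $T_e:(\mZ^n)^e\to\mZ^{R_e}$ be the symmetric multilinear map with $T_e(x,\dots,x)=e!\,F^{(e)}(x)$. The following fact is standard, and follows by slicing and B\'ezout's theorem.

\begin{lemma}\label{grid}
Over any field, a $t$-dimensional algebraic set in affine $N$-space, defined by $O(1)$ equations of degree $O(1)$, has $O_N(H^t)$ points in any product of $N$ sets of size at most $H$.
\end{lemma}

\begin{lemma}\label{rank}
For $\beta\in\mC^{R_e}\setminus\{0\}$, the variety
\[
Z_\beta=\{(y_1,\dots,y_{e-1}):\beta\cdot T_e(y_1,\dots,y_{e-1},\cdot)=0\}
\]
has codimension at least $r$. For large $p$ the system $F$ has rank at least $r$ over $\bar\mF_p$, and $|Z_\beta(\mF_p)|\ll p^{(e-1)n-r}$ for all $\beta\in\mF_p^{R_e}\setminus\{0\}$.
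\end{lemma}

\begin{proof}
The cone $Z_\beta$ meets the diagonal in the set where $\nabla(\beta\cdot F^{(e)})=0$. Intersecting a cone with a linear subspace cannot increase its codimension, so the first claim holds. Having rank at least $r$ is a first order property, so it persists over $\bar\mF_p$ for large $p$. The same argument and Lemma \ref{grid} give the last claim.
\end{proof}

For $H\ge1$ and $y\in\mZ^n$ put $w_H(y)=H^{-n}\exp(-\pi|y|^2/H^2)$. By Poisson summation,
\[
\hat w_H(\xi):=\sum_yw_H(y)\psi(\xi\cdot y)=\sum_{\lambda\in\mZ^n}\exp(-\pi H^2|\xi-\lambda|^2)>0 .
\]
In particular the total mass of $w_H$ lies between $1$ and $O(1)$.

\begin{definition}[Configurations]
Let $y_1,\dots,y_m\in\mZ^n$ be variables, called {\em blocks}. For a monomial $B=y_{i_1}\cdots y_{i_e}$ in the blocks put $|B|=e$, $R_B=R_e$ and $T_B(y)=T_e(y_{i_1},\dots,y_{i_e})$. Squarefree monomials are identified with subsets of $\{1,\dots,m\}$.

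A {\em configuration} is a set $\cB$ of monomials with degrees between $2$ and $D$, together with vectors $c_B\in\mZ^{R_B}$ for $B\in\cB$. Given scales $\mathbf H=(H_1,\dots,H_m)$, write $H_B=H_{i_1}\cdots H_{i_e}$ and
\[
\mE^{\mathbf H}_\cB f=\sum_y\prod_iw_{H_i}(y_i)\prod_{B\in\cB}\Big(H_B^{R_B}\,1_{T_B(y)=c_B}\Big)f(y).
\]
To {\em expand} $B$ is to replace $1_{T_B=c_B}$ by $\int_{\mT^{R_B}}\psi(\gamma\cdot(T_B-c_B))\,d\gamma$.
\end{definition}

A {\em multiaffine phase} is a sum $\Phi=\sum_I\Phi_I$ over subsets $I\subset\{1,\dots,m\}$, where $\Phi_I$ is a real multilinear form in $(y_i)_{i\in I}$.

Our first main tool is positivity. It is an integral version of a familiar property of analytic rank \cite{lovett}, as is Lemma \ref{subadd} below.

\begin{lemma}[Positivity]\label{pos}
Let all members of $\cB$ be squarefree, let $\Phi$ be a multiaffine phase, and let $A\neq\emp$ be a set of blocks. Replace $c_B$ by $0$ whenever $B$ meets $A$, and delete all $\Phi_I$ with $I\not\supset A$. The resulting average is real, and is at least $|\mE^{\mathbf H}_\cB\psi(\Phi)|$.
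\end{lemma}

\begin{proof}
Take $i\in A$ and fix the other blocks. The conditions involving $y_i$ read $My_i=c$ for an integral matrix $M$. The terms $\Phi_I$ with $i\in I$ add up to a linear form $\xi\cdot y_i$. We have
\[
\Big|\sum_{My_i=c}w_{H_i}(y_i)\psi(\xi\cdot y_i)\Big|
\le\int\hat w_{H_i}(\xi+M^t\gamma)\,d\gamma
=\sum_{My_i=0}w_{H_i}(y_i)\psi(\xi\cdot y_i).
\]
The factors $\psi(\Phi_I)$ with $i\notin I$ have modulus one, and all remaining factors are non-negative. This proves the lemma for $\{i\}$. Apply it to each $i\in A$ in turn.
\end{proof}

The second tool is the evaluation of the major arcs. Put $S(\alpha)=\sum_x\omega(x/P)\psi(\alpha\cdot F(x))$, so that $N(P)=\int_{\mT^R}S(\alpha)\,d\alpha$. Let $\fN(\Delta)$ be the set of $\alpha=(\alpha_e)_e$ such that
\[
\alpha_e=a_e/q+\gamma_eP^{-e},\qquad q\le P^\Delta,\quad(a,q)=1,\quad|\gamma_e|\le P^\Delta .
\]

\begin{proposition}\label{major}
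The series $\mathfrak S$ and the integral $\mathfrak J$ converge absolutely. Fix $0<\Delta'\le\Delta\le1/(4R+8)$. There is $\delta>0$ such that every measurable set $\fM$ with $\fN(\Delta')\subset\fM\subset\fN(\Delta)$ satisfies
\[
\int_\fM S(\alpha)\,d\alpha=\mathfrak S\mathfrak J\,P^{n-\cD}+O(P^{n-\cD-\delta}).
\]
\end{proposition}

The proof is in Appendix 2.

\section{Counting integral points - the case of equal degrees}

This section contains the proof of Theorem \ref{equal}. Its estimates, up to and including Proposition \ref{minor}, hold under the hypothesis of either theorem.

The plan is as follows. We measure a frequency $\alpha$ by the bias of $\alpha\cdot T_j$ on tuples that are isotropic for the forms of lower degree. Outside an ancillary variety of large codimension (Lemma \ref{degenerate}), this bias can only grow when we shrink a block and dilate $\alpha$ (Lemma \ref{shrink}). Shrinking in small steps, we reach a scale at which the isotropy conditions can be dropped cheaply.

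At that scale, two biased frequencies cannot differ by certain rational vectors, because the rank is high over finite fields. So biased frequencies are rare (Proposition \ref{moment}), and the most biased ones lie on the major arcs (Proposition \ref{minor}).

\begin{definition}[Relative bias]
Let $2\le j\le D$ and $A=\{1,\dots,j\}$. Let $\cB$ be a family of proper subsets of $A$, each of size at least $2$, with all $c_B=0$. For $\alpha\in\mT^{R_j}$ put
\[
E_\cB(\mathbf H;\alpha)=\mE^{\mathbf H}_\cB\,\psi(\alpha\cdot T_A),\qquad
b_j(P;\alpha)=\min\Big(1,\max_\cB E_\cB(P;\alpha)\Big).
\]
A single number in place of $\mathbf H$ means that all scales are equal to it.
\end{definition}

In this section $j$, $A$ and $\cB$ are as in this definition. By Lemma \ref{pos} we have $E_\cB\ge0$. Summing over $y_1$ first and keeping only the terms with $y_2=0$ gives $b_j(P;\alpha)\ge P^{-n}$. So negligible errors can be absorbed into any fixed positive power of $b_j$.

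\subsection*{$\quad$ Counting lemmas}

Fix $i\in A$, and let $s$ be the sum of the $R_B$ over those $B\in\cB$ that contain $i$. Thus $s\le2^DR'$. Once the blocks $(y_l)_{l\ne i}$ are fixed, the components of these $T_B$ are $s$ linear forms in $y_i$. Call $(y_l)_{l\ne i}$ {\em degenerate} if these forms are linearly dependent.

\begin{lemma}\label{degenerate}
If all $H_l\ge U\ge1$, the degenerate tuples have total mass $O(U^{s-r})$ with respect to $\prod_{l\ne i}w_{H_l}$.
\end{lemma}

\begin{proof}
Fix a non-zero complex vector $(\beta_B)_{B\ni i}$. Consider the tuples for which $\sum_B\beta_B\cdot T_B$ vanishes identically in $y_i$. Choose $B$ maximal with $\beta_B\ne0$, and fix the blocks outside $B$. We obtain $n$ equations in the blocks of $B\setminus\{i\}$, whose homogeneous parts of degree $|B|-1$ define $Z_{\beta_B}$. The points at infinity of their solution set lie in $Z_{\beta_B}$, so this set has codimension at least $r$.

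Letting $(\beta_B)$ vary, we see that the degenerate tuples lie on a variety of codimension at least $r-s$. Now apply Lemma \ref{grid} in cubes of side $U$.
\end{proof}

\begin{lemma}\label{rational}
Let $q\le P$ be a product of $O(1)$ distinct large primes, and let $a\in\mZ^{R_j}$ be non-zero modulo each of them. If $H\ge q\log P$, then $E_\emp(H;a/q)\ll q^{-r}$.
\end{lemma}

\begin{proof}
The sum over $y_j$ equals $\hat w_H(\xi)$ for some $\xi\in q^{-1}\mZ^n$, and this is negligible unless $\xi\in\mZ^n$. In the latter case $(y_1,\dots,y_{j-1})$ reduces to a point of $Z_a(\mF_p)$ for every $p\mid q$. Each residue class modulo $q$ has $w_H$-mass $O(q^{-n})$. So Lemma \ref{rank} and the Chinese remainder theorem give the bound.
\end{proof}

\begin{lemma}\label{subadd}
$E_\emp(H;\alpha)E_\emp(H;\alpha')\ll E_\emp(\sqrt2H;\alpha-\alpha')$.
\end{lemma}

\begin{proof}
Since $E_\emp$ is real, the product equals
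\[
H^{-2jn}\sum_{y,z\in\mZ^{jn}}\exp\Big(-\pi\frac{|y|^2+|y+z|^2}{H^2}\Big)\psi\big(\alpha\cdot T_A(y)-\alpha'\cdot T_A(y+z)\big).
\]
Use the identity $|y|^2+|y+z|^2=\frac12|y|^2+\frac32|y+\frac23z|^2+\frac13|z|^2$. For fixed $z$, the middle term contributes a superposition of mass $1$. The phase is multiaffine in $y$, with top part $(\alpha-\alpha')\cdot T_A$. Apply Lemma \ref{pos} and sum over $z$.
\end{proof}

\subsection*{$\quad$ Reduction to small scales}

The next lemma replaces Davenport's shrinking lemma \cite{davenport}. The leading constant $1$ reflects the fact that the density of the isotropic tuples costs nothing.

\begin{lemma}\label{shrink}
Suppose that all $H_l$ lie in $[U,U^2]$, where $U\ge1$. Let $L$ be a positive integer, and let $\mathbf H'$ arise from $\mathbf H$ on replacing one scale $H_i$ by $H_i'\in[1,H_i/L]$. Then
\[
E_\cB(\mathbf H;\alpha)\le E_\cB(\mathbf H';L\alpha)+O(U^{-r/2}).
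\]
\end{lemma}

\begin{proof}
The normalizing factor $\prod_BH_B^{R_B}$ is at most $U^{2D2^DR'}$. By Lemma \ref{degenerate} and \eqref{standing}, degenerate tuples contribute $O(U^{-r/2})$ to the left side. They contribute a non-negative amount to the right side.

Now fix a non-degenerate tuple $(y_l)_{l\ne i}$. The conditions on $y_i$ define a lattice $\Lambda$ of rank $n-s$. On $\Lambda$ the phase is $\xi\cdot y_i$, for some $\xi$ in the real span of $\Lambda$. The normalizing factor depends on $H_i$ only through $H_i^s$. By Poisson summation,
\[
H_i^s\sum_{y\in\Lambda}w_{H_i}(y)\psi(\xi\cdot y)
=\frac1{\operatorname{covol}\Lambda}\sum_{\lambda\in\Lambda^*}\exp(-\pi H_i^2|\xi-\lambda|^2).
\]
We have $H_i|\xi-\lambda|\ge H_i'|L\xi-L\lambda|$, and $\lambda\mapsto L\lambda$ is an injection of $\Lambda^*$ into itself. So this expression does not decrease when $(H_i,\xi)$ is replaced by $(H_i',L\xi)$. Sum over the tuples.
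\end{proof}

Expanding all members of $\cB$ and applying Lemma \ref{pos}, we also get
\begin{equation}\label{drop}
E_\cB(H;\alpha)\le H^{D2^DR'}E_\emp(H;\alpha).
\end{equation}

\subsection*{$\quad$ Repulsion of biased frequencies}

\begin{proposition}\label{moment}
$\int_{\mT^{R_j}}b_j(P;\alpha)^\theta\,d\alpha\ll P^{-jR_j+\ep}$.
\end{proposition}

\begin{proof}
Fix a large integer $k$ and put $Q=P^{1/k}$. For $1\le l\le k$ let
\[
\Omega_l=\{\alpha:b_j(P;\alpha)\ge Q^{1-l\rho}\}.
\]

Let $\alpha\in\Omega_l$, and let $L$ be a product of $j(k-l)$ positive integers, each at most $Q$. Apply Lemma \ref{shrink} $j(k-l)$ times, taking the blocks in cyclic order. At each step divide one scale by $Q$ and multiply the frequency by one factor of $L$. The scales always lie between two consecutive powers of $Q$, the smaller of which is at least $Q^l$. So the total error is $O(Q^{-lr/2})$, and $E_\cB(Q^l;L\alpha)\gg Q^{1-l\rho}$ for some $\cB$. By \eqref{drop},
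\begin{equation}\label{flat}
E_\emp(Q^l;L\alpha)\gg Q^{1-lr/2}.
\end{equation}

Let $q_0$ be a product of $l+j(k-l)$ distinct primes from the interval $(Q/(2\log P),\,Q/\log P]$. Suppose that $\alpha,\alpha'\in\Omega_l$ and $\alpha-\alpha'=a/q_0$ with $a$ integral. We claim that $a$ is non-zero modulo fewer than $l$ of these primes.

Otherwise let $q$ be a product of $l$ primes modulo which $a\neq0$, and take $L=q_0/q$. Then \eqref{flat} and Lemmas \ref{subadd} and \ref{rational} give
\[
Q^{2-lr}\ll E_\emp(\sqrt2Q^l;a/q)\ll Q^{-lr}(\log P)^{O(1)},
\]
which is false for large $P$. This proves the claim.

It follows that each coset of the subgroup $(q_0^{-1}\mZ/\mZ)^{R_j}$ contains $O(Q^{lR_j})$ points of $\Omega_l$. Hence
\[
\operatorname{meas}\Omega_l\ll(Q^l/q_0)^{R_j}\ll(Q^l/P)^{jR_j}(\log P)^{O(1)} .
\]
Put $\Omega_0=\emp$. Since $\rho\theta=DR$, we have $b_j^\theta\le Q^{1-(l-1)DR}$ on $\Omega_l\setminus\Omega_{l-1}$, and $b_j^\theta\le QP^{-DR}$ outside $\Omega_k$. So the integral is $O(Q^{DR+2}P^{-jR_j})$. As $k$ is arbitrary, the proposition follows.
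\end{proof}

Let $\fM_j(P,\Delta)$ be the set of $\alpha\in\mT^{R_j}$ such that $\|q\alpha\|\le P^{\Delta-j}$ for some integer $1\le q\le P^\Delta$.

\begin{proposition}\label{minor}
Fix $0<\Delta\le1$. If $\alpha\notin\fM_j(P,\Delta)$, then $b_j(P;\alpha)<P^{-\Delta/(2D)}$.
\end{proposition}

\begin{proof}
Put $\delta=\Delta/(2D)$, $K=P^{\Delta/(j+1)}$ and $P'=P/K\ge P^{1/2}$. Suppose that $E_\cB(P;\alpha)\ge P^{-\delta}$ for some $\cB$. Applying Lemma \ref{shrink} once to each block, we get $E_\cB(P';t\alpha)\gg P^{-\delta}$ for every integer $1\le t\le K$.

For $|\eta|\le P'^{-j}$ we can write
\[
\prod_iw_{P'}(y_i)=\phi(y/P')\,\psi(\eta\cdot T_A(y))\prod_iw_{2P'}(y_i),
\]
where $\phi(u)=2^{jn}\exp(-3\pi|u|^2/4)\,\psi(-P'^j\eta\cdot T_A(u))$. The function $\phi(y/P')$ is a superposition of mass $O(1)$. So Lemma \ref{pos} gives $E_\cB(2P';t\alpha+\eta)\gg P^{-\delta}$.

By Proposition \ref{moment}, the balls of radius $P'^{-j}$ around the points $t\alpha$ therefore cover a set of measure $O(P^{\delta+\ep}P'^{-jR_j})$. Since $\delta<\Delta/(j+1)$, two of these balls meet. This gives $1\le q\le K$ with $\|q\alpha\|\le2K^jP^{-j}\le P^{\Delta-j}$.
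\end{proof}

\begin{proof}[Proof of Theorem \ref{equal}]
Fix $\Delta=1/(8R+16)$ and a small $\eta>0$, and put $P_0=P^{1-\eta}$. Weyl differencing $d-1$ times gives
\[
|P^{-n}S(\alpha)|^{2^{d-1}}\ll P^{-dn}\sum_{|y_1|,\dots,|y_{d-1}|\ll P}\Big|\sum_x\omega_y(x/P)\,\psi\big(\alpha\cdot T_d(y_1,\dots,y_{d-1},x)\big)\Big|,
\]
where the functions $\omega_y$ have uniformly bounded supports and derivatives.

Write the inner phase as $\xi\cdot x$. The inner sum is $O(P^n)$, and it is negligible unless $\|\xi\|\le1/P_0$. In the latter case $\hat w_{P_0}(\xi)\gg1$. So, up to a negligible error, the right side is $O(E_\emp((P,\dots,P,P_0);\alpha))$. Since $R'=0$ there are no degenerate tuples, and Lemma \ref{shrink} holds with no error term. As $E_\emp=O(1)$, we obtain
\[
|S(\alpha)|\ll P^n\,b_d(P_0;\alpha)^{2^{1-d}} .
\]

Let $\fM=\fM_d(P_0,\Delta)$. By Propositions \ref{moment} and \ref{minor},
\[
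\int_{\mT^R\setminus\fM}|S(\alpha)|\,d\alpha\ll P^n\,P_0^{-dR-(2^{1-d}-\theta)\Delta/(2d)+\ep}.
\]
Recall that $\theta<2^{1-d}$. So for small $\eta$ this is $O(P^{n-dR-\delta})$ with $\delta>0$. For small $\eta$ we also have $\fN(\Delta/4)\subset\fM\subset\fN(2\Delta)$, and Proposition \ref{major} completes the proof.
\end{proof}

\section{Counting integral points - the case of differing degrees}

This section contains the proof of Theorem \ref{mixed}.

Here is the plan. A form of high degree may contain multiples of the lower forms. One frequency of high degree may then resonate with many frequencies of lower degree. For this reason we do not estimate $|S(\alpha)|$. We keep the lower equations, and bound sums over the variety they define by a power of $b_j$ (Corollary \ref{relative}).

To do so we remove, one family at a time, the conditions that do not appear in the definition of $b_j$. After expanding a condition we bound each term in two ways: through the original frequency and through the new one. By Proposition \ref{moment}, a small power of the second bound pays for the expansion. Squarefree conditions are removed in Lemma \ref{squarefree}. The others are removed in Proposition \ref{cut}, in decreasing order of degree.

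All scales now equal $P$, and we omit them from the notation. No configuration below has more than $2D^2$ blocks, so none has more than $M=\binom{2D^2+D}{D}\le2^{2D^2+D-1}$ members. Since $\theta\le4D\cdot16^{-D^2}$, we have
\begin{equation}\label{small}
M\theta\le2^{-D^2}.
\end{equation}

\subsection*{$\quad$ Squarefree configurations}

\begin{lemma}\label{squarefree}
Let all members of $\cB$ be squarefree.

a) $\mE_\cB1\ll P^\ep$.

b) Let $A$ be a set of $j$ blocks, $2\le j\le D$, that is contained in no member of $\cB$. Let $\Phi$ be a multiaffine phase with $\Phi_A=\alpha\cdot T_A$ and $\Phi_I=0$ for $I\supsetneq A$. Then
\[
|\mE_\cB\psi(\Phi)|\ll P^\ep\, b_j(\alpha)^{1-|\cB|\theta}.
\]
\end{lemma}

\begin{proof}
We prove both parts by induction on the number $|\cB|$ of members.

Part a) is clear if $\cB=\emp$. Otherwise expand a maximal $B\in\cB$. By b) for $\cB\setminus\{B\}$, together with \eqref{small} and Proposition \ref{moment},
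\[
\mE_\cB1\ll P^{|B|R_B+\ep}\int b_{|B|}(\gamma)^{1/2}\,d\gamma\ll P^\ep .
\]

In b), Lemma \ref{pos} lets us assume that $\Phi=\alpha\cdot T_A$, and that $c_B=0$ whenever $B$ meets $A$. Suppose first that every member of $\cB$ is a subset of $A$. Then the average is $O(E_\cB(P;\alpha))$. It is also $O(P^\ep)$ by a), so it is $O(P^\ep b_j(\alpha))$.

Otherwise expand a maximal member $B$ among those not contained in $A$. It is maximal in $\cB$. We obtain the averages
\[
\mE_{\cB\setminus\{B\}}\,\psi(\alpha\cdot T_A+\gamma\cdot T_B).
\]
Neither of $A$ and $B$ contains the other, so the induction hypothesis applies with each of them. Put $a=1-(|\cB|-1)\theta$. The last average is then
\[
\ll P^\ep\min\big(b_j(\alpha),b_{|B|}(\gamma)\big)^a\le P^\ep\, b_j(\alpha)^{a-\theta}\,b_{|B|}(\gamma)^\theta .
\]
Multiply by $P^{|B|R_B}$, integrate over $\gamma$ and use Proposition \ref{moment}.
\end{proof}

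\subsection*{$\quad$ Reduction to squarefree configurations}

We say that $\cB$ has {\em level $\le k$} if all its non-squarefree members have degree at most $k$. Put $m_k=2D(D-k)$ and $a_k=2^{-k(D+1)}$. By \eqref{small}, we have $M\theta\le a_k/2$ for $0\le k\le D-1$.

\begin{proposition}\label{cut}
Let $1\le k\le D-1$, and let $\cB$ have level $\le k$.

a) If there are at most $m_k+D$ blocks, then $\mE_\cB1\ll P^\ep$.

b) Suppose that there are at most $m_k$ blocks. Let $A$ be a squarefree monomial of degree $j$, $2\le j\le D$, that divides no member of $\cB$. For $i\in A$ let $f_i$ be a function independent of $y_i$, with $|f_i|\le1$. Then
\[
\Big|\mE_\cB\,\psi(\alpha\cdot T_A)\prod_{i\in A}f_i\Big|\ll P^\ep\, b_j(\alpha)^{a_k}.
\]
\end{proposition}

The proof is by induction on $k$, and the inductive step rests on the next lemma. For a monomial $B=\prod_iy_i^{n_i}$ write $B!=\prod_in_i!$.

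\begin{lemma}\label{polar}
Let $2\le k\le D$, and assume Proposition \ref{cut} for $k-1$. Let $\cB'$ have level $\le k-1$ and at most $m_k+D$ blocks. Let $\cN$ be a set of non-squarefree monomials of degree $k$, and let $\Phi$ be a multiaffine phase. Then for every $B_0\in\cN$ and all frequencies $\gamma_B$,
\[
\Big|\mE_{\cB'}\,\psi\Big(\Phi+\sum_{B\in\cN}\gamma_B\cdot T_B\Big)\Big|\ll P^\ep\, b_k(B_0!\,\gamma_{B_0})^{a_{k-1}} .
\]
\end{lemma}

\begin{proof}
Write $B_0=\prod_iy_i^{n_i}$. For $t\ge1$, Poisson summation shows that the $t$-fold convolution of $w_P$ equals $w_{\sqrt tP}$ times a factor $1+O(\exp(-cP^2))$. Moreover $w_P/w_{\sqrt tP}$ is a superposition of mass $O(1)$. Hence, for each $i$ with $n_i\ge2$, we may substitute
\[
y_i=y_{i,1}+\dots+y_{i,n_i}
\]
and give each new block the weight $w_P$. This adds linear phases and a negligible error. There are now at most $m_k+2D=m_{k-1}$ blocks.

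Each $T_B$ becomes a linear combination, with positive integer coefficients, of the $T_{\tilde B}$. Here $\tilde B$ runs over the lifts of $B$ to monomials in the new blocks. For $B\in\cB'$, split the condition $T_B=c_B$ according to the values $c_{\tilde B}$ of all the $T_{\tilde B}$. Values exceeding $P^{|B|+\ep}$ make a negligible contribution. If $B$ has $u$ lifts, then one value is determined by the others, so there remain $O(P^{(u-1)|B|R_B+\ep})$ choices. Up to $P^\ep$, this is the ratio of the new normalizing factor to the old one. It therefore suffices to bound averages over the configuration $\tilde\cB$ of all lifts, uniformly in its constants.

Lifts of squarefree monomials are squarefree, so $\tilde\cB$ has level $\le k-1$. Let $A$ be the squarefree lift of $B_0$. The monomial $B_0$ divides no squarefree monomial and no monomial of degree less than $k$. So $A$ divides no member of $\tilde\cB$ and no monomial arising from $\Phi$. Among the lifts of members of $\cN$, it divides only itself.

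The phase is thus $B_0!\,\gamma_{B_0}\cdot T_A$ plus terms each of which omits a block of $A$. Proposition \ref{cut} b) for $k-1$ gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cut}]
a) For $k=1$ this is Lemma \ref{squarefree}. For $k\ge2$, let $\cN$ be the set of non-squarefree members of degree $k$. If it is empty, use the case $k-1$. Otherwise expand its members. By Lemma \ref{polar}, each resulting average is
\[
\ll P^\ep\min_{B\in\cN}b_k(B!\,\gamma_B)^{a_{k-1}}\le P^\ep\prod_{B\in\cN}b_k(B!\,\gamma_B)^\theta .
\]
Multiplication by $B!$ preserves Haar measure, so Proposition \ref{moment} gives a).

b) We first remove the $f_i$ by a weighted Cauchy--Schwarz argument, as in \cite{gt}. For $J\subset A$, replace each block $y_i$ with $i\in J$ by two blocks $y_i^0,y_i^1$. For $\tau\in\{0,1\}^J$, let $y^\tau$ be the tuple that has $y_i^{\tau_i}$ in each place $i\in J$.

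Let $\cB^J$ consist of the distinct monomials $B(y^\tau)$ with $B\in\cB$, each carrying the constant $c_B$. It has level $\le k$ and at most $m_k+D$ blocks. With $\mathcal C$ denoting complex conjugation, put
\[
g_J=\psi(\alpha\cdot T_A)\prod_{i\in A\setminus J}f_i,\qquad
\cS_J=\mE_{\cB^J}\prod_{\tau\in\{0,1\}^J}\mathcal C^{|\tau|}g_J(y^\tau).
\]
The average to be bounded is $\cS_\emp$.

Let $i\in A\setminus J$. Apply Cauchy--Schwarz in the blocks other than $y_i$, with respect to their weights and the normalized conditions that do not involve $y_i$. This measure has mass $O(P^\ep)$ by a). The factors coming from $f_i$ do not involve $y_i$, so $|\cS_J|^2\ll P^\ep\cS_{J\cup\{i\}}$. After $j$ steps we get
\[
|\cS_\emp|^{2^j}\ll P^\ep\cS_A,\qquad
\cS_A=\mE_{\cB^A}\psi(\Phi),\qquad
\Phi=\alpha\cdot T_j\big((y_i^0-y_i^1)_{i\in A}\big).
\]
The monomial $A^0=\prod_{i\in A}y_i^0$ divides no member of $\cB^A$. Since $a_k=a_{k-1}/2^{D+1}$, it remains to show that
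\begin{equation}\label{goal}
\cS_A\ll P^\ep\, b_j(\alpha)^{a_{k-1}/2}.
\end{equation}

For $k=1$ this is Lemma \ref{squarefree} b). For $k\ge2$, expand the set $\cN$ of non-squarefree members of $\cB^A$ of degree $k$, and put $\cB'=\cB^A\setminus\cN$. In the phase $\Phi+\sum_{B\in\cN}\gamma_B\cdot T_B$, every term except $\alpha\cdot T_{A^0}$ omits a block of $A^0$. So the case $k-1$ bounds its average over $\cB'$ by $O(P^\ep b_j(\alpha)^{a_{k-1}})$.

Lemma \ref{polar} bounds the same average in terms of each $\gamma_B$. Since $|\cN|\theta\le a_{k-1}/2$, a geometric mean of these bounds shows that it is
\[
\ll P^\ep\, b_j(\alpha)^{a_{k-1}/2}\prod_{B\in\cN}b_k(B!\,\gamma_B)^\theta .
\]
Integrating with Proposition \ref{moment} gives \eqref{goal}.
\end{proof}

\subsection*{$\quad$ The asymptotic formula}

Put $a=a_{D-1}$, so that $\theta\le a/2$. Let
\[
X_j=\{x\in\mZ^n:F^{(e)}(x)=0\text{ for all }e<j\},\qquad\cD_j=\sum_{e<j}eR_e .
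\]

\begin{corollary}\label{relative}
For $2\le j\le D$, $\alpha\in\mT^{R_j}$ and $\xi\in\mR^n$,
\[
\sum_{x\in X_j}\exp(-\pi|x|^2/P^2)\,\psi(\alpha\cdot F^{(j)}(x)+\xi\cdot x)\ll P^{n-\cD_j+\ep}\,b_j(\alpha)^a .
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{polar} with $k=j$ and a single block $x$. Take $\cB'=\{x^e:2\le e<j\}$ with zero constants, $\cN=\{x^j\}$, and $\gamma$ with $j!\,\gamma=\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
Put $\Delta_2=1/(D(4R+8))$ and $\Delta_{D+1}=0$. We shall choose $\Delta_2>\Delta_3>\dots>\Delta_D>0$, each small in terms of the one before.

Let $\fM_e=\fM_e(P,\Delta_e)$ and $\fM=\prod_e\fM_e$. Then $\fN(\Delta_D/2)\subset\fM\subset\fN(D\Delta_2)$, so Proposition \ref{major} evaluates the integral of $S$ over $\fM$. The complement of $\fM$ is the disjoint union of the sets
\[
U_j=\{\alpha:\alpha_j\notin\fM_j,\ \alpha_e\in\fM_e\text{ for all }e>j\},\qquad2\le j\le D .
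\]
On $U_j$ the frequencies $\alpha_e$ with $e<j$ are unrestricted. Integrating over them restricts the sum defining $S$ to $x\in X_j$.

Fix $\alpha_e\in\fM_e$ for $e>j$, and consider the function
\[
x\mapsto\omega(x/P)\exp(\pi|x|^2/P^2)\,\psi\Big(\sum_{e>j}\alpha_e\cdot F^{(e)}(x)\Big).
\]
It is the product of two factors. The first is bounded and periodic, with period at most $P^{D\Delta_{j+1}}$. The second is $\phi(x/P)$, where $\phi$ has fixed compact support and its derivatives of order at most $n+1$ are $O(P^{(n+1)\Delta_{j+1}})$. So the function is a superposition of mass $O(P^{C\Delta_{j+1}})$. Here and below $C$ depends only on $n$, $D$ and $R$.

The set of these $(\alpha_e)_{e>j}$ has measure $O(P^{C\Delta_{j+1}-\sum_{e>j}eR_e})$. Corollary \ref{relative}, followed by Propositions \ref{moment} and \ref{minor}, now gives
\begin{align*}
\int_{U_j}S(\alpha)\,d\alpha
&\ll P^{n-\cD+jR_j+2C\Delta_{j+1}+\ep}\int_{\alpha_j\notin\fM_j}b_j(\alpha_j)^a\,d\alpha_j\\
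&\ll P^{n-\cD+2C\Delta_{j+1}-a\Delta_j/(4D)+\ep}.
\end{align*}
Choosing $\Delta_{j+1}\le a\Delta_j/(16CD)$ gives a power saving for every $j$.
\end{proof}

\section{Appendix 1}

Let $K$ be $\mR$ or $\mQ_p$. Let $O$ be a fixed bounded interval if $K=\mR$, and let $O=\mZ_p$ otherwise. We bound the measure of sublevel sets, uniformly in $p$ and in lower order terms. The exponent is the one suggested by the bound for log canonical thresholds in \cite{dfem}. The proof is a determinant argument in the manner of \cite{bp}.

There are $\nu=\binom{N+t}{t}$ monomials of degree at most $N$ in $t$ variables. The exponents of any one variable in these monomials add up to $\sigma=\nu N/(t+1)$.

\begin{lemma}\label{vand}
Let $Y\subset O^t$ have measure $V>0$. Then $Y$ contains $\nu$ points at which the matrix of values of these monomials has determinant $\gg_{t,N,\ep}V^{(1+\ep)\sigma}$ in absolute value.
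\end{lemma}

\begin{proof}
A subset of $K$ of measure $\ell$ contains $N+1$ points at mutual distances $\gg\ell$. This settles the case $t=1$.

For $t\ge2$, sort the fibres of $Y$ over the first coordinate dyadically by measure. We find $\ell$ and $V'$ with $\ell V'\gg V^{1+\ep}$ such that the fibres over a set of measure $\ell$ all have measure at least $V'$. In this set choose $z_0,\dots,z_N$ at mutual distances $\gg\ell$. In the fibre over $z_i$, choose points by induction for the degree $N-i$.

Replace the monomials by the polynomials
\[
(x_1-z_0)\cdots(x_1-z_{i-1})\,x_2^{u_2}\cdots x_t^{u_t},\qquad i+u_2+\dots+u_t\le N .
\]
This does not change the determinant, and it makes the matrix block triangular. The product of the determinants of the diagonal blocks is $\gg\ell^\sigma V'^{(1+\ep)\sigma}$.
\end{proof}

\begin{proposition}\label{sublevel}
Let $2\le j\le D$, and let $\beta\in K^{R_j}$ have norm $1$. Let $h:K^n\to K^n$ be any polynomial map of degree at most $j-2$. Then for $0<\delta\le1$,
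\[
\operatorname{meas}\{x\in O^n:|\nabla(\beta\cdot F^{(j)})(x)+h(x)|\le\delta\}\ll\delta^{r/(j-1)-\ep},
\]
uniformly in $\beta$, $h$ and $p$.
\end{proposition}

\begin{proof}
By the definition of rank, we can choose linear coordinates $x=(v,z)$ with $v\in K^r$, and $r$ linear combinations of the components of $\nabla(\beta\cdot F^{(j)})$, with the following property. Their restrictions $G_1,\dots,G_r$ to $z=0$ have no common non-zero zero over $\bar K$.

Then $K[v]$ is a free module over $K[G_1,\dots,G_r]$, with a basis of monomials $\mu$ of degree at most $r(j-2)$. So the products $\mu G^u$ of degree at most $N$ form a basis of the polynomials of degree at most $N$. Let $\kappa\ne0$ be the determinant of this basis with respect to the monomials.

These choices can be made with bounded coefficients and with $|\kappa|\gg_N1$. For $\mR$ and for each fixed $p$, this follows from compactness of the unit sphere, since a choice that works for $\beta$ also works nearby. For large $p$, make the choices over $\mF_p$ and lift them to $\mZ_p$, so that $\kappa$ is a unit. This is possible by Lemma \ref{rank}, because the choices need only avoid the zeros of a non-zero polynomial of bounded degree.

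Fix $z$. Let $Y\subset K^r$ be the corresponding slice of our set, and let $V$ be its measure. Let $g_i(v)$ be the chosen combinations of the components of $\nabla(\beta\cdot F^{(j)})+h$. The leading form of $g_i$ is $G_i$, so the basis $\mu g^u$ also has determinant $\kappa$.

On $Y$ we have $|\mu g^u|\ll\delta^{|u|}$, and $|u|\ge\deg(\mu g^u)/(j-1)-r$. The degrees of the basis elements add up to $r\sigma$. Evaluating at the points given by Lemma \ref{vand}, we get
\[
V^{(1+\ep)\sigma}\ll\delta^{r\sigma/(j-1)-r\nu}.
\]
Since $\nu/\sigma=(r+1)/N$, taking $N$ large gives $V\ll\delta^{r/(j-1)-\ep}$. Now integrate over $z$.
\end{proof}

\section{Appendix 2}

\begin{lemma}\label{local}
There is $\eta>0$ such that $I(\gamma)\ll(1+|\gamma|)^{-2R-\eta}$, and $S(q,a)\ll q^{-2R-\eta}$ whenever $(a,q)=1$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem it suffices to treat $q=p^k$, at the price of decreasing $\eta$.

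Let $k=1$, with $p$ large. Take the largest $j$ such that $a_j\not\equiv0\pmod p$. Weyl differencing and Lemma \ref{rank} give $|S(p,a)|^{2^{j-1}}\ll p^{-r}$. This suffices, because $r>2^DR$.

In the remaining cases put $f=\gamma\cdot F$ and $\lambda=\max_e|\gamma_e|$. In the $p$-adic case we take $\gamma=a/p^k$, so that $\lambda=p^k$. In the real case we may assume that $\lambda$ is large. We claim that the sum or integral is
\[
\ll\operatorname{meas}\{x\in O^n:|\nabla f(x)|\le\lambda^{2/3}\}+\lambda^{-2R-1}.
\]

In the $p$-adic case put $l=\lceil k/2\rceil$, so that $l\le2k/3$. The sum over a residue class modulo $p^l$ vanishes unless $|\nabla f|\le p^l$ on that class.

In the real case use a smooth partition of unity into pieces of diameter $\lambda^{-1/2}$. On each piece $\nabla f$ varies by $O(\lambda^{1/2})$. If $|\nabla f|>\lambda^{2/3}$ somewhere on a piece, then repeated integration by parts bounds its contribution by any negative power of $\lambda$. This proves the claim.

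Under the hypothesis of Theorem \ref{equal}, apply Proposition \ref{sublevel} with $\delta=\lambda^{-1/3}$. This suffices, because $r/(3(d-1))>2R$.

Under the hypothesis of Theorem \ref{mixed}, choose $j$ maximizing $|\gamma_j|\lambda^{j/(3D)}$. Then
\[
|\gamma_j|\ge\lambda^{2/3+1/(3D)},\qquad|\gamma_e|\le|\gamma_j|\lambda^{-1/(3D)}\quad\text{for }e>j .
\]
Divide $\nabla f$ by a scalar of absolute value $|\gamma_j|$, and collect the terms with $e<j$ into $h$. Our set then lies in a sublevel set with $\delta\ll\lambda^{-1/(3D)}$. Proposition \ref{sublevel} suffices again, because $r/(3D^2)>2R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{major}]
By Lemma \ref{local}, $\mathfrak S$ and $\mathfrak J$ converge absolutely. Moreover, the total absolute contribution to $\mathfrak S\mathfrak J$ from $q>P^{\Delta'}$ or $|\gamma|>P^{\Delta'}$ is $O(P^{-\eta\Delta'})$.

The arcs that make up $\fN(\Delta)$ are disjoint, and their total measure is $O(P^{(2R+1)\Delta-\cD})$. On each arc, split the sum $S(\alpha)$ into residue classes modulo $q$ and compare with an integral. This gives
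\[
S(\alpha)=P^nS(q,a)I(\gamma)+O(P^{n-1+2\Delta}).
\]
Integrate over $\fM$. The accumulated error is $O(P^{n-\cD-1+(2R+3)\Delta})$, and $(2R+3)\Delta<1/2$.
\end{proof}

\end{document}
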